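\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\jump}{\mathsf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Lipschitz-free spaces, paths of bounded variation, and retractions from the bidual}
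\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lindenstrauss asked in 1964 whether every Banach space is a Lipschitz retract of its bidual. Kalton found a nonseparable counterexample and left the separable case open. We give a negative answer in the separable case. Our construction embeds a metric space of staircase functions into its \emph{Lipschitz-free space}, passes to \emph{bounded variation paths} in that space, and renorms the paths so that their endpoints dominate. The resulting space has the Schur property and a monotone finite-dimensional decomposition, and it admits neither a coarse retraction from its bidual nor a uniformly continuous retraction from the bidual ball. Working with $p$-variation instead, we obtain a counterexample all of whose iterated duals are separable. Finally, we solve the corresponding linear problem for Lipschitz-free spaces: for a separable Banach space $X$, the space $\cF(X)$ is complemented in its bidual if and only if $X$ is isomorphic to a Hilbert space. In particular, $\cF(\ell_2)$ is complemented in its bidual and $\cF(\ell_1)$ is not.
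\end{abstract}

\maketitle

\section{Introduction}

Many constructions in Banach space theory are easy to carry out on finite sets, and are then assembled by a weak$^*$ limit. The limit takes values in the bidual $X^{**}$, and one needs a way to return to $X$. A bounded linear projection need not exist, as $c_0$ shows. However, Lindenstrauss~\cite{lindenstrauss_nonlinear} found a \emph{Lipschitz} retraction of $\ell_\infty$ onto $c_0$, and asked whether every Banach space is such a retract of its bidual; see also~\cite{BL}. Kalton~\cite{kalton_embeddings} constructed a nonseparable space which is not. The separable case is recorded as open in~\cite{kalton_embeddings,GLZ,HQ}.

A closely related linear question concerns the Lipschitz-free space $\cF(X)$ over a Banach space. If $\cF(\ell_1)$ were complemented in its bidual, then every space Lipschitz isomorphic to $\ell_1$ would be linearly isomorphic to it, and for this reason the question has received attention~\cite{GLZ,CKK_complement}. When $X$ is finite dimensional, $\cF(X)$ is complemented in its bidual~\cite{CKK_complement}.

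Our construction resembles one from topological data analysis. Giusti and Lee~\cite{GL} study time-varying persistence diagrams in two steps. They first place the diagrams isometrically in a Lipschitz-free space, and then work in the Banach space of bounded variation paths in it, which they analyze through the path signature. We take two similar steps with Betti curves of very simple diagrams. Only the first level of the signature is needed, which for a path starting at the origin is its endpoint. In the bidual, a Betti curve can be lifted to a path which jumps to it ``at time infinity''. A retraction would have to move these jumps to finite times in a uniformly continuous way, and we show that this is impossible.

\subsection{Contributions and Outline}

We fix terminology in Section~\ref{sec:background}. The first part of the article concerns nonlinear retractions: we linearize the space of staircases in Section~\ref{sec:staircases}, study paths in Section~\ref{sec:paths}, and build the counterexamples in Section~\ref{sec:retractions}. The second part, Section~\ref{sec:linear}, concerns linear projections and can be read independently. Our results are the following.

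\begin{itemize}
    \item We solve the separable case of Lindenstrauss's problem (Theorem~\ref{thm:main}). We construct a separable space $X$ such that every uniformly continuous map $\rho: B_{X^{**}}\to X$ satisfies $\sup_{x\in B_X}\|\rho(x)-x\|\geq 1/2$. There is also no coarse retraction of $X^{**}$ onto $X$.

    \item We show that strong structural assumptions do not change the answer. The space can be chosen with a monotone finite-dimensional decomposition, and either with the Schur property or with all iterated duals separable. There are also counterexamples which are Lipschitz-free spaces, and counterexamples with a Schauder basis (Corollary~\ref{cor:more}).

    \item We determine the separable Banach spaces $X$ for which $\cF(X)$ is complemented in its bidual: they are exactly those isomorphic to a Hilbert space (Theorem~\ref{thm:linear}). This answers the question about $\cF(\ell_1)$ in the negative.
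\end{itemize}

\subsection{Previous and Related Work}

The closest earlier work is Kalton's nonseparable example~\cite{kalton_embeddings}, which rests on the absence of a uniformly continuous section of $\ell_\infty\to\ell_\infty/c_0$ on the unit ball. The device of renorming the domain of a quotient map so that the quotient norm dominates, and then summing the renormed spaces, is due to Kalton~\cite{kalton_embeddings,kalton_uniform}. We apply it to a different quotient map. In the positive direction, he showed that spaces with an unconditional finite-dimensional decomposition, and separable order continuous lattices, are Lipschitz retracts of their biduals~\cite{kalton_embeddings}. Our examples show that unconditionality cannot be dropped from the first statement.

Interlacing tuples were introduced into nonlinear geometry by Kalton~\cite{kalton_coarse}, and Lemma~\ref{lem:concentration} is a variant of his concentration argument. Our path spaces are of the kind studied by James~\cite{james}, Lindenstrauss~\cite{lindenstrauss_james} and Bellenot~\cite{bellenot}. Lifting a summation map to the bidual by a weak$^*$ limit is an idea of Johnson~\cite{johnson}. \medskip

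On the linear side, C\'uth, Kalenda and Kaplick\'y~\cite{CKK_complement} proved that $\cF(X)$ is complemented in its bidual when $\dim X<\infty$, by a projection of norm one if $X$ is Euclidean. Our treatment of Hilbert space uses their description of free spaces by vector fields modulo divergence-free ones~\cite{CKK_isometric}. It also uses a pointwise projection modeled on the tangent spaces to a measure of~\cite{BBS,AM}. \medskip

Two neighboring problems have recently been answered in preprints, which give separable Lipschitz equivalent spaces that are not isomorphic~\cite{openai_iso}, and a uniformly discrete metric space whose free space fails the bounded approximation property~\cite{openai_bap}. We use neither result, and our examples have the metric approximation property. Our statements about which questions were open refer to the sources cited above; we know of no earlier solution to either of our two problems.

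\section{Retractions and Lipschitz-Free Spaces}
\label{sec:background}

All Banach spaces are real, $B_X$ is the closed unit ball of $X$, and we regard $X$ as a subspace of $X^{**}$. We fix a free ultrafilter $\cU$ on $\N=\{1,2,\ldots\}$. A \emph{monotone finite-dimensional decomposition} (FDD) of $X$ is a sequence of finite rank contractions $P_n$ such that $P_nP_m=P_{\min(n,m)}$ and $P_nx\to x$ for all $x\in X$.

\subsection{Uniform and Coarse Retractions}

For a map $\rho:B_{X^{**}}\to X$, define its \emph{modulus} and its \emph{defect} by
\[
    \omega_\rho(t)=\sup\{\|\rho(x)-\rho(y)\| : \|x-y\|\leq t\},
    \qquad
    \Delta_\rho=\sup_{x\in B_X}\|\rho(x)-x\|.
\]

\begin{definition}
    A \emph{uniform retraction on the ball} is a uniformly continuous map $\rho:B_{X^{**}}\to X$ with $\Delta_\rho=0$. A \emph{coarse retraction} is a map $\rho:X^{**}\to X$ such that, for some $L$,
    \[
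        \|\rho(x)-\rho(y)\|\leq L\|x-y\|+L \quad (x,y\in X^{**}),
        \qquad
        \|\rho(x)-x\|\leq L\quad (x\in X).
    \]
\end{definition}

A Lipschitz retraction of $X^{**}$ onto $X$ provides maps of both kinds. Both kinds pass to complemented subspaces.

\begin{lemma}
\label{lem:complemented}
    Let $\iota:Y\to X$ and $\pi:X\to Y$ be bounded operators with $\pi\iota=\mathrm{id}_Y$ and $\|\iota\|\leq1$. If $\rho$ is a retraction for $X$ of either kind, then $\rho'=\pi\rho\iota^{**}$ is one of the same kind for $Y$. For any map $\rho:B_{X^{**}}\to X$, we have $\omega_{\rho'}\leq\|\pi\|\omega_\rho$ and $\Delta_{\rho'}\leq\|\pi\|\Delta_\rho$.
\end{lemma}
\begin{proof}
    The operator $\iota^{**}$ is a contraction, and $\rho'(y)-y=\pi(\rho(\iota y)-\iota y)$ for $y\in Y$.
\end{proof}

\subsection{Lipschitz-Free Spaces}

Let $M$ be a metric space with a base point $0$, and let $\Lip_0(M)$ be the space of real Lipschitz functions vanishing at $0$, normed by the Lipschitz constant. The \emph{Lipschitz-free space} $\cF(M)$ is the closed span in $\Lip_0(M)^*$ of the evaluations $\delta_x$. We use the following standard facts~\cite{weaver}.

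\begin{enumerate}
    \item The map $x\mapsto\delta_x$ is an isometry. A Lipschitz map from $M$ to a Banach space which vanishes at $0$ extends uniquely to an operator on $\cF(M)$, whose norm is the Lipschitz constant.
    \item We have $\cF(M)^*=\Lip_0(M)$, and bounded pointwise convergent sequences in $\Lip_0(M)$ converge weak$^*$.
    \item If $M$ is separable and $\nu$ is a finite signed Borel measure with bounded support, then $f\mapsto\int f\,d\nu$ is the element $\int\delta_x\,d\nu(x)$ of $\cF(M)$.
\end{enumerate}

We also need three results on Banach spaces.

\begin{theorem}[\cite{GK}]
\label{thm:GK}
    Every separable Banach space $X$ is isomorphic to a complemented subspace of $\cF(X)$.
\end{theorem}

\begin{theorem}[\cite{kaufmann}]
\label{thm:kaufmann}
    For every Banach space $X$, the spaces $\cF(X)$ and $\cF(B_X)$ are isomorphic.
\end{theorem}

\begin{theorem}[\cite{LT}]
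\label{thm:LT}
    Suppose that for some $\lambda$, every finite-dimensional subspace of $X$ is the range of a projection of norm at most $\lambda$. Then $X$ is isomorphic to a Hilbert space.
\end{theorem}

\section{A Banach Space for Staircases}
\label{sec:staircases}

\subsection{Staircases and Interlacing}

Fix $k\geq2$, and let $[\N]^k$ be the set of tuples $a=(a_1<\cdots<a_k)$ in $\N$. We say that $a$ and $b$ \emph{interlace} if $a_1<b_1<a_2<\cdots<a_k<b_k$, and we write $a<b$ if $a_k<b_1$. Viewing $a$ as a barcode with bars $[1,a_i]$, its Betti curve is the \emph{staircase}
\[
    s_a(t)=\#\{i : a_i\geq t\},\qquad t\in\N.
\]
If $a$ and $b$ interlace, then $s_b-s_a$ is the indicator function of the union of the $k$ disjoint intervals $(a_i,b_i]$. If $a<b$, then $s_b-s_a$ takes the value $k$ at $t=b_1$. The next definition records what a linearization has to retain of these two facts.

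\begin{definition}
\label{def:model}
    A \emph{$k$-model} consists of a Banach space $Z$ with a monotone FDD $(P_n)$ with ranges $Z_n$, an exponent $p\in[1,\infty)$ with $k^{1-1/p}\leq2$, and a map $\sigma:[\N]^k\to B_Z\cap\bigcup_nZ_n$ such that
    \begin{enumerate}
        \item $\|\sigma(a)-\sigma(b)\|\leq2/k$ whenever $a$ and $b$ interlace; and
        \item $\|\sigma(a)-\sigma(b)\|\geq1$ whenever $a<b$.
    \end{enumerate}
\end{definition}

\subsection{Two Models}

\paragraph{The Free Model}
Let $\Sigma_k$ be the set of finitely supported nonincreasing functions $\N\to\{0,\ldots,k\}$, with the supremum metric and the zero function as base point.

\begin{lemma}
    The space $Z=\cF(\Sigma_k)$, with $p=1$ and $\sigma(a)=\delta_{s_a}/k$, is a $k$-model.
\end{lemma}
\begin{proof}
    The truncations $s\mapsto s\one_{[1,n]}$ are $1$-Lipschitz, fix the base point, and have finite range. They extend to finite rank contractions $P_n$ on $Z$ with $P_nP_m=P_{\min(n,m)}$. Each $\delta_s$ is fixed by $P_n$ for large $n$, so $(P_n)$ is a monotone FDD and $\sigma(a)\in\bigcup_nZ_n$. Since $\delta$ is an isometry, $\|\sigma(a)\|=1$, and the distances in (1) and (2) are $1/k$ and $1$.
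\end{proof}

\paragraph{The James Model}
For $1<q<\infty$, the James space $J_q$ consists of the real null sequences $x$ for which
\[
    \|x\|=\sup_{t_0<\cdots<t_m}\Big(\sum_{i=1}^m|x_{t_i}-x_{t_{i-1}}|^q\Big)^{1/q}
\]
is finite. The truncations $P_nx=x\one_{[1,n]}$ form a monotone FDD.

\begin{lemma}
    Let $q=2k$. The space $Z=J_q$, with $p=q/(q-1)$ and $\sigma(a)=s_a/k$, is a $k$-model.
\end{lemma}
\begin{proof}
    We have $k^{1-1/p}=k^{1/q}\leq2$. The sequence $\sigma(a)$ is finitely supported and decreases from $1$ to $0$, so it has norm $1$. If $a$ and $b$ interlace, then $s_b-s_a$ takes values in $\{0,1\}$ and changes value at most $2k$ times, so its norm is at most $(2k)^{1/q}\leq2$. If $a<b$, then $s_b-s_a$ takes the values $k$ and $0$, so its norm is at least $k$.
\end{proof}

\section{Paths of Staircases and Their Endpoints}
\label{sec:paths}

Throughout this section we fix a $k$-model, and we set $Z_0=\{0\}$.

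\subsection{Bounded Variation Paths}

We consider discrete paths in $Z$ which can only use the subspace $Z_t$ at time $t$.

\begin{definition}
    The Banach space $V_p(Z)$ consists of the sequences $\gamma=(\gamma_t)_{t\geq0}$ with $\gamma_t\in Z_t$ and finite \emph{$p$-variation}
    \[
        |\gamma|_p=\sup_{t_0<\cdots<t_m}\Big(\sum_{i=1}^m\|\gamma_{t_i}-\gamma_{t_{i-1}}\|^p\Big)^{1/p}.
    \]
\end{definition}

Let $S_n$ be the finite rank contraction which stops a path at time $n$, so that $(S_n\gamma)_t=\gamma_{\min(t,n)}$. Then $|\gamma-S_n\gamma|_p$ is the $p$-variation of $\gamma$ on $[n,\infty)$, and
\begin{equation}
\label{eq:tail}
    \lim_{n\to\infty}|\gamma-S_n\gamma|_p=0.
\end{equation}
Indeed, otherwise there would be infinitely many successive finite intervals on which the $p$-variation is bounded below, and $|\gamma|_p$ would be infinite. In particular, the \emph{endpoint} $\gamma_\infty=\lim_t\gamma_t$ exists in $Z$, and $\|\gamma_\infty\|\leq|\gamma|_p$.

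For $z\in Z_n$, let $\jump_nz$ be the path which equals $0$ before time $n$ and equals $z$ from time $n$ on. It has endpoint $z$, and $|\jump_nz|_p=\|z\|$.

\subsection{Concentration of Endpoints}

The following lemma shows that a family of paths which varies little between interlacing tuples cannot keep its endpoints apart.

\begin{lemma}
\label{lem:concentration}
    Let $f:[\N]^k\to V_p(Z)$ be bounded, and suppose that $|f(a)-f(b)|_p\leq\eta$ whenever $a$ and $b$ interlace. Then there is a point $z\in Z$ with the following property. For all $N\in\N$ and $\theta>0$, there is $a\in[\N]^k$ with $a_1>N$ and
    \[
        \|f(a)_\infty-z\|\leq k^{1-1/p}\eta+\theta.
    \]
\end{lemma}
\begin{proof}
    Set $f_k=f$. For $i=k,\ldots,1$ and each time $t$, define
    \[
        f_{i-1}(a_1,\ldots,a_{i-1})_t=\lim_{n\to\cU}f_i(a_1,\ldots,a_{i-1},n)_t.
    \]
    These limits exist in norm because $Z_t$ is finite dimensional. The $p$-variation is lower semicontinuous under pointwise limits, so every $f_i$ is a bounded map into $V_p(Z)$. Here $f_0$ is a single path, and we let $z$ be its endpoint. Put
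    \[
        h_i(a_1,\ldots,a_i)=f_i(a_1,\ldots,a_i)-f_{i-1}(a_1,\ldots,a_{i-1}).
    \]
    Then $f(a)=f_0+\sum_{i=1}^kh_i(a_1,\ldots,a_i)$, and for every fixed $t$,
    \begin{equation}
    \label{eq:null}
        \lim_{n\to\cU}|S_th_i(a_1,\ldots,a_{i-1},n)|_p=0.
    \end{equation}

    Fix $\tau>0$. We choose integers $N<a_1<b_1<\cdots<a_k<b_k$ and times $0=t_0<t_1<\cdots<t_{2k}$ such that the paths
    \[
        g_{2i-1}=h_i(a_1,\ldots,a_i),\qquad g_{2i}=-h_i(b_1,\ldots,b_i)
    \]
    satisfy
    \[
        |S_{t_{j-1}}g_j|_p\leq\tau\quad\text{and}\quad|g_j-S_{t_j}g_j|_p\leq\tau\qquad(1\leq j\leq2k).
    \]
    At step $j$, we use~\eqref{eq:null} to choose the next integer so that the first inequality holds, and then use~\eqref{eq:tail} to choose $t_j$.

    The sum $g=\sum_jg_j$ equals $f(a)-f(b)$, so $|g|_p\leq\eta$. Over the interval $[t_{j-1},t_j]$, the increment of $g_j$ is within $2\tau$ of $(g_j)_\infty$, and the increment of every other $g_l$ has norm at most $\tau$. Thus
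    \[
        \|(g_j)_\infty\|\leq\|g_{t_j}-g_{t_{j-1}}\|+(2k+1)\tau.
    \]
    Summing over the $k$ odd values of $j$ and applying H\"older's inequality, we obtain
    \[
        \|f(a)_\infty-z\|\leq\sum_{i=1}^k\|(g_{2i-1})_\infty\|\leq k^{1-1/p}\eta+k(2k+1)\tau.
    \]
    It remains to take $\tau$ small.
\end{proof}

\subsection{The Endpoint Norm}

We now make it cheap to change the time at which a path jumps.

\begin{definition}
    For $0<\eps<1$, let $Y_\eps$ be the space $V_p(Z)$ with the equivalent norm
    \[
        \|\gamma\|_\eps=\max\{\eps|\gamma|_p,\ \|\gamma_\infty\|\}.
    \]
\end{definition}

\begin{lemma}
\label{lem:fdd}
    The space $Y_\eps$ has a monotone FDD.
\end{lemma}
\begin{proof}
    For $n\geq1$, let $(T_n\gamma)_t=\gamma_t$ for $t<n$, and $(T_n\gamma)_t=P_n\gamma_\infty$ for $t\geq n$. These operators have finite rank and satisfy $T_nT_m=T_{\min(n,m)}$. The path $T_n\gamma$ is the image under $P_n$ of $(\gamma_0,\ldots,\gamma_{n-1},\gamma_\infty,\gamma_\infty,\ldots)$. Hence $T_n$ increases neither the $p$-variation nor the norm of the endpoint. Finally, $T_n\gamma-S_n\gamma=\jump_n(P_n\gamma_\infty-\gamma_n)$ tends to $0$, so $T_n\gamma\to\gamma$ by~\eqref{eq:tail}.
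\end{proof}

\begin{proposition}
\label{prop:inequality}
    Every map $\rho:B_{Y_\eps^{**}}\to Y_\eps$ satisfies
    \begin{equation}
    \label{eq:main}
        1\leq2\Delta_\rho+2\omega_\rho(2\eps)+\frac{4}{\eps}\,\omega_\rho\Big(\frac2k\Big).
    \end{equation}
\end{proposition}
\begin{proof}
    We may assume that the right side is finite. For $z\in\bigcup_nZ_n$, the path $\jump_nz$ is defined for all large $n$, and $\|\jump_nz\|_\eps=\|z\|$. Therefore
    \[
        \Lambda z=\text{weak}^*\text{-}\lim_{n\to\cU}\jump_nz
    \]
    defines a linear contraction $\Lambda:\bigcup_nZ_n\to Y_\eps^{**}$. If $z\in Z_m$ and $n\geq m$, then $\jump_nz-\jump_mz$ has endpoint $0$ and $p$-variation at most $2\|z\|$. By weak$^*$ lower semicontinuity of the norm,
    \begin{equation}
    \label{eq:close}
        \|\Lambda z-\jump_mz\|\leq2\eps\|z\|.
    \end{equation}

    Define $f(a)=\rho(\Lambda\sigma(a))$. Given $a$, choose $m$ with $\sigma(a)\in Z_m$. Since $\jump_m\sigma(a)\in B_{Y_\eps}$, we find from~\eqref{eq:close} that $\|f(a)-\jump_m\sigma(a)\|_\eps\leq\omega_\rho(2\eps)+\Delta_\rho$. Thus $f$ is bounded, and
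    \begin{equation}
    \label{eq:endpoints}
        \|f(a)_\infty-\sigma(a)\|\leq\omega_\rho(2\eps)+\Delta_\rho.
    \end{equation}
    If $a$ and $b$ interlace, then $\|\Lambda\sigma(a)-\Lambda\sigma(b)\|\leq2/k$, so
    \[
        |f(a)-f(b)|_p\leq\eta,\qquad\text{where }\eta=\omega_\rho(2/k)/\eps.
    \]

    Let $\theta>0$. We apply Lemma~\ref{lem:concentration} once to obtain a tuple $a$, and again with $N=a_k$ to obtain a tuple $a'>a$. Since $k^{1-1/p}\leq2$, we have $\|f(a)_\infty-f(a')_\infty\|\leq4\eta+2\theta$. Together with~\eqref{eq:endpoints}, this gives
    \[
        1\leq\|\sigma(a)-\sigma(a')\|\leq2\omega_\rho(2\eps)+2\Delta_\rho+4\eta+2\theta.
    \]
    Letting $\theta\to0$ completes the proof.
\end{proof}

\section{Application: Spaces That Are Not Retracts of Their Biduals}
\label{sec:retractions}

For integers $k,m\geq2$, let $Y^F_{k,m}$ and $Y^J_{k,m}$ be the spaces $Y_{1/m}$ built from the free $k$-model and the James $k$-model, respectively. Define
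\[
    X_F=\Big(\bigoplus_{k,m\geq2}Y^F_{k,m}\Big)_{\ell_1},
    \qquad
    X_J=\Big(\bigoplus_{k,m\geq2}Y^J_{k,m}\Big)_{\ell_2}.
\]

\begin{theorem}
\label{thm:main}
    The spaces $X_F$ and $X_J$ are separable and have monotone FDDs. The space $X_F$ has the Schur property, and all iterated duals of $X_J$ are separable. If $X$ is either of these spaces, then
    \begin{enumerate}
        \item every uniformly continuous map $\rho:B_{X^{**}}\to X$ has defect $\Delta_\rho\geq1/2$; and
        \item there is no coarse retraction of $X^{**}$ onto $X$.
    \end{enumerate}
    In particular, $X$ is not a Lipschitz retract of $X^{**}$, and $B_X$ is not a uniform retract of $B_{X^{**}}$.
\end{theorem}
\begin{proof}
    Enumerate the summands of $X$. Applying the operator $T_n$ of Lemma~\ref{lem:fdd} in each of the first $n$ summands, and zero in the others, gives a monotone FDD. Thus $X$ is separable.

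    Passing to increments identifies $V_1(Z)$ with the $\ell_1$-sum of the finite-dimensional spaces $Z_n$. The Schur property is preserved by isomorphisms and by $\ell_1$-sums, so $X_F$ has it. All iterated duals of $Y^J_{k,m}$ are separable by Proposition~\ref{prop:duals}. The same holds for $X_J$, since the dual of an $\ell_2$-sum is the $\ell_2$-sum of the duals.

    Each summand is the range of a norm one projection on $X$. By Lemma~\ref{lem:complemented} and Proposition~\ref{prop:inequality}, every map $\rho:B_{X^{**}}\to X$ therefore satisfies
    \begin{equation}
    \label{eq:all}
        1\leq2\Delta_\rho+2\omega_\rho(2/m)+4m\,\omega_\rho(2/k)\qquad\text{for all }k,m\geq2.
    \end{equation}
    If $\rho$ is uniformly continuous, we let $k\to\infty$ and then $m\to\infty$ to obtain (1).

    For (2), suppose that $\rho$ is a coarse retraction with constant $L$. For $R>0$, the map $x\mapsto\rho(Rx)/R$ on $B_{X^{**}}$ has defect at most $L/R$ and modulus at most $Lt+L/R$. Substituting in~\eqref{eq:all} and letting $R\to\infty$ gives $1\leq4L/m+8Lm/k$. This is false when $k=m^2$ and $m>12L$.
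\end{proof}

\begin{corollary}
\label{cor:more}
    The Lipschitz-free spaces $\cF(X_F)$ and $\cF(X_J)$ admit neither a uniform retraction on the ball nor a coarse retraction. The same is true of some Banach space with a Schauder basis.
\end{corollary}
\begin{proof}
    The first claim follows from Theorem~\ref{thm:GK} and Lemma~\ref{lem:complemented}. For the second, we use that a separable space with the bounded approximation property is isomorphic to a complemented subspace of a space with a basis~\cite{pelczynski}. This applies to $X_F$, which has an FDD.
\end{proof}

\begin{remark}
    Every Banach space is locally complemented in its bidual, by the principle of local reflexivity. Thus $X_J\subset X_J^{**}$ is a locally complemented subspace which is not a Lipschitz retract, although both spaces are separable. We refer to~\cite{HQ} for the relation between these two notions.
\end{remark}

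\section{Application: Linear Projections onto Lipschitz-Free Spaces}
\label{sec:linear}

We now ask when the retraction onto a Lipschitz-free space can be taken to be linear.

\begin{theorem}
\label{thm:linear}
    Let $X$ be a separable Banach space. Then $\cF(X)$ is complemented in $\cF(X)^{**}$ if and only if $X$ is isomorphic to a Hilbert space.
\end{theorem}

Both directions concern vector fields carried by sets of measure zero. Such a field defines an element of the bidual by differentiating smoothed Lipschitz functions. A projection must discard the part of the field which is transverse to its support, and this can be done with uniform bounds only in a Hilbert space.

\subsection{From Free Spaces to Subspaces}

Let $E\neq\{0\}$ be a finite-dimensional subspace of $X$, equipped with Lebesgue measure. We first show that an operator from $L^1(E)$ to $\cF(X)$ cannot detect transverse derivatives along $E$.

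\begin{lemma}
\label{lem:transverse}
    Let $A:L^1(E)\to\cF(X)$ be a bounded operator, and let $(h_j)$ be a uniformly bounded sequence of measurable functions supported in a compact set $K\subset E$. Let $(f_j)$ be $L$-Lipschitz functions on $X$ which vanish on $E$ and on $\{x:\dist(x,E)>r_j\}$, where $r_j\to0$. Then $\langle Ah_j,f_j\rangle\to0$.
\end{lemma}
\begin{proof}
    Otherwise, we may assume that $|\langle Ah_j,f_j\rangle|>c>0$ for all $j$. For $t>0$, put
    \[
        \psi_t(x)=\min\{1,\max\{0,\dist(x,E)/t-1\}\}.
    \]
    This function is $1/t$-Lipschitz, and equals $1$ where $\dist(x,E)\geq2t$. Since $|f_j|\leq L\,\dist(\cdot,E)$, the product $f_j\psi_t$ is $3L$-Lipschitz. It converges to $f_j$ pointwise as $t\to0$, and hence weak$^*$. Because $Ah_j\in\cF(X)$, there is $t_j>0$ such that $g_j=f_j\psi_{t_j}$ satisfies $|\langle Ah_j,g_j\rangle|>c$.

    The function $g_j$ vanishes outside $\{t_j\leq\dist(\cdot,E)\leq r_j\}$. Passing to a subsequence, we may assume that $r_{j+1}<t_j$. Then every finite sum $\sum_j\pm g_j$ is locally $3L$-Lipschitz, and hence $3L$-Lipschitz. Applying $A^*:\Lip_0(X)\to L^\infty(E)$ to all of these sums, we find that $\sum_j|A^*g_j|\leq3L\|A\|$ almost everywhere. Therefore
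    \[
        \sum_j|\langle Ah_j,g_j\rangle|\leq3L\|A\|\,\mathrm{vol}(K)\,\sup_j\|h_j\|_\infty<\infty,
    \]
    which is a contradiction.
\end{proof}

\begin{proposition}
\label{prop:necessary}
    Suppose that there is a projection $P$ of $\cF(X)^{**}$ onto $\cF(X)$ with norm $\lambda$. Then every finite-dimensional subspace $E$ of $X$ is the range of a projection on $X$ of norm at most $\lambda$.
\end{proposition}
\begin{proof}
    Let $d=\dim E\geq1$. Fix $\eta>0$ and a finite-dimensional space $G$ with $E\subset G\subset X$. It suffices to find a projection of $G$ onto $E$ of norm at most $(1+\eta)\lambda$. Indeed, bounded sets in $E$ are relatively compact, so we can then take a pointwise limit along an ultrafilter as $G$ increases and $\eta\to0$.

    \emph{Fields along $E$.} For $f\in\Lip_0(X)$, let $f^{(n)}$ be the convolution of $f|_G$ with a smooth probability density supported in $\frac1nB_G$. For $h\in L^1(E)$ and $v\in G$, define $T(h,v)\in\cF(X)^{**}=\Lip_0(X)^*$ by
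    \[
        T(h,v)(f)=\lim_{n\to\cU}\int_Eh(e)\,\partial_vf^{(n)}(e)\,de.
    \]
    This is bilinear in $(h,v)$, and $\|T(h,v)\|\leq\|h\|_1\|v\|$. If $v\in E$ and $h\in C_c^\infty(E)$, then integration by parts gives
    \begin{equation}
    \label{eq:tangent}
        T(h,v)(f)=-\int_E\partial_vh(e)\,f(e)\,de,
    \end{equation}
    so $T(h,v)\in\cF(X)$ in this case. For each $v\in G$, let $A_v:L^1(E)\to\cF(X)$ be the operator $A_vh=PT(h,v)$.

    \emph{Test functions.} Set $R=e^{1/\eta}$. Let $\chi(r)$ be $1$ for $r\leq1$, be $1-\eta\log r$ for $1\leq r\leq R$, and be $0$ for $r\geq R$. The map $\Phi(x)=\chi(\|x\|)x$ is $(1+\eta)$-Lipschitz, since for $0<\|x\|\leq\|y\|$ we have
    \[
        \|\Phi(x)-\Phi(y)\|\leq\|x-y\|+\eta\|x\|\log\frac{\|y\|}{\|x\|}\leq(1+\eta)\|x-y\|.
    \]
    For $j\in\N$, let $D_j$ be a maximal $3R/j$-separated subset of $B_E$ containing $0$. Comparing volumes gives $|D_j|\geq(j/3R)^d$. Fix a smooth probability density $h$ on $E$, supported in the open unit ball, and define
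    \[
        \Phi_j(x)=\frac1j\sum_{c\in D_j}\Phi(j(x-c)),
        \qquad
        h_j(e)=\frac{j^d}{|D_j|}\sum_{c\in D_j}h(j(e-c)).
    \]
    In each sum, the terms are supported in disjoint closed balls. Hence $\Phi_j$ is $(1+\eta)$-Lipschitz and $\Phi_j(0)=0$. Likewise, $h_j$ is a probability density supported in $2B_E$ and bounded by $(3R)^d\|h\|_\infty$.

    \emph{The projection.} For $v\in G$ and $x^*\in X^*$, put
    \[
        b(v,x^*)=\lim_{j\to\cU}\langle A_vh_j,\,x^*\circ\Phi_j\rangle.
    \]
    This is a bilinear form of norm at most $(1+\eta)\lambda$, so it defines an operator $Q:G\to X^{**}$ with the same bound.

    Suppose that $v\in E$. Then $A_vh_j=T(h_j,v)$, and $\Phi_j(e)=e-c$ on the support of the term of $h_j$ indexed by $c$. By~\eqref{eq:tangent}, we get $b(v,x^*)=x^*(v)$. Thus $Q$ is the identity on $E$.

    Suppose next that $x^*$ annihilates $E$. Since $\Phi_j(E)\subset E$, the function $x^*\circ\Phi_j$ vanishes on $E$. It also vanishes at distance greater than $R/j$ from $E$. By Lemma~\ref{lem:transverse}, $b(v,x^*)=0$ for every $v\in G$. Thus the range of $Q$ lies in $E^{\perp\perp}=E$.
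\end{proof}

\subsection{Vector Measures on the Hilbert Ball}

Let $B$ be the closed unit ball of a separable Hilbert space $H$ with a fixed orthonormal basis. In the weak topology $B$ is compact and metrizable, and its weak and norm Borel sets coincide. We let $\Lip_0(B)^*$ act on all Lipschitz functions by declaring it to annihilate constants. \medskip

\paragraph{Representing Measures}
Let $\cC$ be the algebra of smooth functions of finitely many coordinates, restricted to $B$. For $f\in\cC$, the gradient $\nabla f$ belongs to the space $C(B;H)$ of weak-to-norm continuous maps, and its supremum norm is the Lipschitz constant of $f$ on $B$. The dual of $C(B;H)$ is the space $\cM$ of $H$-valued Borel measures of finite variation, and each $T\in\cM$ has a density with respect to its variation $|T|$; see~\cite{DU}. We say that $T\in\cM$ \emph{represents} $\phi\in\Lip_0(B)^*$ if
\[
    \phi(f)=\int\langle\nabla f,dT\rangle\qquad\text{for all }f\in\cC.
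\]
By the Hahn--Banach theorem, every $\phi$ is represented by some $T$ with $\|T\|\leq\|\phi\|$. Let $\cN$ be the subspace of measures which represent an element of $\cF(B)$.

\begin{lemma}
\label{lem:module}
    Each $T\in\cN$ represents exactly one element $\partial T\in\cF(B)$, and $\|\partial T\|\leq\|T\|$. The subspace $\cN$ is closed, and is invariant under multiplication by bounded Borel functions.
\end{lemma}
\begin{proof}
    Every $1$-Lipschitz function on $B$ is a pointwise limit of $1$-Lipschitz functions in $\cC$. To see this, extend it to $H$, restrict it to the span of the first $n$ basis vectors, and mollify. Hence $\cC$ is $1$-norming for $\cF(B)$. This gives uniqueness and the norm bound. It follows that $\cN$ is closed, because $(\partial T_n)$ is Cauchy whenever $(T_n)$ is.

    Let $T\in\cN$ and $g\in\cC$. For $f\in\cC$, the product rule gives
    \[
        \int\langle\nabla f,g\,dT\rangle=(\partial T)(fg)-\int f\,\langle\nabla g,dT\rangle.
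    \]
    Both sides vanish on constants, so we may regard the right side as a functional on $\Lip_0(B)$. Its second term is integration against a finite signed measure, and so lies in $\cF(B)$. Its first term lies in $\cF(B)$ as well: multiplication by $g$ is bounded on $\Lip_0(B)$, and its adjoint sends $\delta_x$ to $g(x)\delta_x$. Thus $gT\in\cN$. By the Stone--Weierstrass theorem, $\cC$ is dense in $L^1(|T|)$. Since $\cN$ is closed, $gT\in\cN$ for every bounded Borel function $g$.
\end{proof}

\paragraph{Pointwise Projection}
Call two measures in $\cM$ \emph{orthogonal} if their densities with respect to a common dominating measure are orthogonal almost everywhere. This does not depend on the dominating measure. The measures which are orthogonal to every element of $\cN$ form a subspace $\cN^\perp$, and $\cN\cap\cN^\perp=\{0\}$.

\begin{lemma}
\label{lem:pointwise}
    We have $\cM=\cN\oplus\cN^\perp$, and the associated projection $\Pi:\cM\to\cN$ is a contraction.
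\end{lemma}
\begin{proof}
    Write $T\in\cM$ as $T=vm$, where $m=|T|$ and $\|v\|=1$ almost everywhere. By Lemma~\ref{lem:module},
    \[
        N=\{u\in L^2(m;H) : um\in\cN\}
    \]
    is a closed subspace of $L^2(m;H)$ which is invariant under multiplication by indicator functions. Let $w$ be the orthogonal projection of $v$ onto $N$. For $u\in N$ and every Borel set $D$, we have $\int_D\langle v-w,u\rangle\,dm=0$. Thus $\langle v-w,u\rangle=0$ almost everywhere. Taking $u=w$ shows that $\|w\|\leq\|v\|$ almost everywhere, so $\|wm\|\leq\|T\|$.

    It remains to check that $(v-w)m\in\cN^\perp$. Let $S\in\cN$, and write $S=um+S'$, where $S'$ is carried by an $m$-null Borel set $D_0$. For $n\in\N$, let $D_n=\{\|u\|\leq n\}\setminus D_0$. Then $\one_{D_n}um=\one_{D_n}S\in\cN$, so $\one_{D_n}u\in N$. Hence $\langle v-w,u\rangle=0$ $m$-almost everywhere on each $D_n$, and therefore on $B$. This says that $(v-w)m$ is orthogonal to $S$.
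\end{proof}

\begin{proposition}
\label{prop:sufficient}
    There is a norm one projection of $\cF(B)^{**}$ onto $\cF(B)$.
\end{proposition}
\begin{proof}
    For $\phi\in\cF(B)^{**}=\Lip_0(B)^*$, choose a representing measure $T$ and set $P\phi=\partial\Pi T$. If $T'$ also represents $\phi$, then $T-T'$ represents $0\in\cF(B)$. Thus $T-T'\in\cN$, and $\partial\Pi(T-T')=\partial(T-T')=0$. Hence $P$ is well defined and linear. Choosing $T$ with $\|T\|\leq\|\phi\|$ shows that $\|P\|\leq1$. If $\phi\in\cF(B)$, then $T\in\cN$, and $P\phi=\partial T=\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
    If $\cF(X)$ is complemented in its bidual, then $X$ is isomorphic to a Hilbert space by Proposition~\ref{prop:necessary} and Theorem~\ref{thm:LT}. Conversely, if $X$ is isomorphic to $H$, then $\cF(X)$ is isomorphic to $\cF(H)$, and hence to $\cF(B)$ by Theorem~\ref{thm:kaufmann}. Being complemented in the bidual is an isomorphic invariant, so Proposition~\ref{prop:sufficient} completes the proof.
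\end{proof}

\section{Conclusion}

Spaces of bounded variation paths, normed mainly by their endpoints, give separable Banach spaces which are not Lipschitz, uniform or coarse retracts of their biduals. Neither an FDD nor the separability of all duals prevents this. For free spaces over separable Banach spaces, linear complementation in the bidual holds exactly in the Hilbertian case. We close with three questions that our methods do not decide.

\begin{itemize}
    \item \textbf{Classical free spaces.} By Theorem~\ref{thm:linear}, neither $\cF(\ell_1)$ nor $\cF(c_0)$ is complemented in its bidual. Is either of them a Lipschitz retract of its bidual?

    \item \textbf{Subspaces of $c_0$.} Lemma~\ref{lem:concentration} relies on a lower $\ell_p$-estimate for successive pieces of a path, which is unavailable in $c_0$. Is every subspace of $c_0$ a Lipschitz retract of its bidual?

    \item \textbf{The Lipschitz structure of $\ell_1$.} Theorem~\ref{thm:linear} closes one route to showing that a space Lipschitz isomorphic to $\ell_1$ is linearly isomorphic to it. Can the failure of complementation be turned into a counterexample?
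\end{itemize}

\appendix

\section{Notation}

\begin{center}
\begin{tabular}{ll} \toprule
    \multicolumn{2}{c}{Retractions and Staircases}\\ \midrule
    $\omega_\rho,\ \Delta_\rho$ & modulus and defect of a map $\rho:B_{X^{**}}\to X$\\
    $\cF(M)$ & Lipschitz-free space over $M$\\
    $s_a,\ \Sigma_k$ & staircase of a tuple, and the space of staircases of height at most $k$\\
    $(Z,p,\sigma)$ & a $k$-model, with FDD $(P_n)$ and ranges $Z_n$\\ \midrule
    \multicolumn{2}{c}{Paths}\\ \midrule
    $V_p(Z)$ & paths of finite $p$-variation with $\gamma_t\in Z_t$\\
    $S_n\gamma,\ \gamma_\infty$ & stopped path and endpoint\\
    $\jump_nz$ & path which jumps to $z$ at time $n$\\
    $Y_\eps$ & $V_p(Z)$ with the endpoint norm\\ \bottomrule
\end{tabular}
\end{center}

\section{Iterated Duals of Path Spaces}

The following computation is in the spirit of~\cite{lindenstrauss_james,bellenot}. We write $Z^{(n)}$ for the $n$th dual of $Z$.

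\begin{proposition}
\label{prop:duals}
    Let $1<p<\infty$, and let $Z$ have a monotone FDD. If all iterated duals of $Z$ are separable, then so are those of $V_p(Z)$. In particular, all iterated duals of $V_p(J_q)$ are separable for $1<q<\infty$.
\end{proposition}
\begin{proof}
    Let $K=\{\gamma\in V_p(Z):\gamma_\infty=0\}$, and put $R_n\gamma=(\gamma_0,\ldots,\gamma_n,0,0,\ldots)$. These operators are contractions on $K$. Since $\gamma-R_n\gamma=(\gamma-S_n\gamma)+\jump_{n+1}\gamma_n$, they form a monotone FDD of $K$ by~\eqref{eq:tail}.

    Suppose that $u_1,\ldots,u_m\in K$ are supported in successive intervals which partition the set of times. Consider the increments of $u=\sum_iu_i$ along a partition. An increment with both ends in the $i$th interval is an increment of $u_i$. Any other increment satisfies $\|u_t-u_s\|^p\leq2^{p-1}(\|u_t\|^p+\|u_s\|^p)$, and each interval contains at most two ends of such increments. Therefore
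    \[
        \Big|\sum_iu_i\Big|_p^p\leq(1+2^p)\sum_i|u_i|_p^p.
    \]
    As $p>1$, bounded block sequences are weakly null, and so the FDD is shrinking. By the standard description of the bidual of a space with a shrinking FDD~\cite[Sections 1.b and 1.g]{LT_book}, $K^*$ is separable, and $K^{**}$ is the space of sequences $\gamma_t\in Z_t$ with $\sup_n|R_n\gamma|_p<\infty$. This supremum lies between $|\gamma|_p$ and $2|\gamma|_p$. Hence $K^{**}$ is isomorphic to the separable space $V_p(Z)$, with the canonical embedding of $K$ given by inclusion.

    The endpoint map $V_p(Z)\to Z$ has kernel $K$. It is onto, since every point of $Z$ is the sum of an absolutely convergent series with terms in $\bigcup_nZ_n$. Thus $K^{**}/K\cong Z$, and
    \[
        K^{***}\cong K^*\oplus(K^{**}/K)^*\cong K^*\oplus Z^*.
    \]
    Dualizing gives $K^{(n+2)}\cong K^{(n)}\oplus Z^{(n)}$ for all $n\geq1$. By induction, all iterated duals of $K$ are separable, and this includes those of $V_p(Z)\cong K^{**}$.

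    For the last statement, we first apply the argument with exponent $q$ and $Z=\R$. In that case $K$ is isomorphic to $J_q$, so all iterated duals of $J_q$ are separable. We then apply it with exponent $p$ and $Z=J_q$.
\end{proof}

\end{document}
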